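\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\BC}{\operatorname{BC}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Rows}{\mathcal R}
\newcommand{\Law}{\mathsf P}
\newcommand{\hid}{\,/\,}
\newcommand{\lead}[1]{\smallskip\noindent\textbf{#1}}

\title{Private-Coin Connectivity Sketches\\ with Near-Optimal Length $\widetilde\Theta(n^{1/3})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In distributed graph sketching, each vertex of an $n$-vertex graph sees its own neighborhood and sends one message to a referee, who must decide whether the graph is connected. With shared randomness, the optimal message length is $\Theta(\log^3 n)$ [Ahn, Guha, and McGregor, SODA 2012; Yu, SODA 2021]. With private coins only, the best known protocol sends $O(\sqrt n\log n)$ bits per vertex [Holm, King, Thorup, Zamir, and Zwick, FOCS 2019], and the optimal length has remained open.

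We determine it up to logarithmic factors: it is $\widetilde\Theta(n^{1/3})$. We give a private-coin protocol that reports all connected components from messages of $O(n^{1/3}\log^{5/3}n)$ bits. It rests on \emph{cut amplification}, which Parter and Tzalik [2026] introduced to compress fault-tolerant connectivity oracles. We then prove that every private-coin protocol for connectivity with error at most $1/3$ needs $\Omega(n^{1/3}/\log^{2/3}n)$ bits. The lower bound places no restriction on the form of the messages.
\end{abstract}

\section{Introduction}\label{sec:intro}

A distributed graph sketch describes a graph by one short message from each vertex. Let $G$ be a simple undirected graph on $[n]$. In the model of Becker et al.~\cite{BMNRST11}, vertex $v$ knows $n$, its own identifier, and the identifiers of its neighbors. All vertices simultaneously send a message to a \emph{referee}, who has no other information about $G$. The cost is the length of the longest message. The basic problem in this model is \emph{connectivity}, and we study its cost when the vertices have no common source of randomness.

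\lead{The role of shared randomness.}
The sketches of Ahn, Guha, and McGregor~\cite{AGM12} solve connectivity with $O(\log^3n)$ bits per vertex. This is optimal for finding a spanning forest, by Nelson and Yu~\cite{NY19}, and for the decision problem, by Yu~\cite{Yu21}. These sketches need the two endpoints of an edge to hash it in the same way, so that the edge cancels when their messages are added. The hash function must therefore be shared. Becker, Montealegre, Rapaport, and Todinca~\cite{BMRT14} separated public-coin, private-coin, and deterministic sketches for other problems, but the private-coin cost of connectivity remained undetermined.

\lead{The square-root bound.}
Holm, King, Thorup, Zamir, and Zwick~\cite{HKTZZ19} gave the first sublinear private-coin protocol. They proved that if every vertex reports $q$ random incident edges, then in expectation only $O(n/q)$ edges join different components of the sample. A fixed error-correcting code recovers these edges with another $\widetilde O(n/q)$ bits per vertex. Taking $q=\sqrt n$ yields a spanning forest from $O(\sqrt n\log n)$-bit messages. Their sampling bound is tight, and their protocol has remained the best one known even for deciding connectivity; see~\cite{HL26}.

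\begin{question}\label{q:upper}
Can private-coin sketches decide connectivity with $n^{1/2-\Omega(1)}$ bits per vertex?
\end{question}

\lead{Known lower bounds.}
Robinson and Tan~\cite{RT26} recently proved that \emph{deterministic} protocols need $\Omega(n^{1/3})$ bits. The best deterministic protocol, due to Holm and Lolck~\cite{HL26}, uses $n/3+O(\log n)$ bits. The bound of~\cite{RT26} extends to exponentially small error. However, its proof allows public coins, and so it cannot give a polynomial bound for constant error. Holm and Lolck note that it is open whether restricting to private coins strengthens the $\Omega(\log^3n)$ bound at all.

General results on simultaneous messages do not help here. For two players, private coins save at most a quadratic amount over determinism~\cite{BK97}. Fischer, Oshman, and Zwick~\cite{FOZ16} extend this to the \emph{total} communication of many players. A graph can be described with $n^2$ bits, so this route yields at most a constant number of bits per vertex.

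\begin{question}\label{q:lower}
What is the optimal message length for connectivity with private coins and constant error?
\end{question}

\lead{Our Results.}
We resolve both questions, the second up to logarithmic factors. Our starting point is the work of Parter and Tzalik~\cite{PT26} on deterministic fault-tolerant connectivity oracles. They showed that fixed sketches of $\widetilde O(t)$ bits per vertex distinguish an empty cut from every nonempty cut with at most $3t^2/4$ edges. They call this property \emph{cut amplification}. To handle larger cuts they store sparsifiers computed from the whole graph, which no single vertex could produce. In Section~\ref{sec:upper}, we show that private sampling can take the place of these sparsifiers.

\begin{theorem}\label{thm:upper}
There is a private-coin protocol with messages of $O(n^{1/3}\log^{5/3}n)$ bits that, on every simple $n$-vertex graph, reports the connected components with probability at least $2/3$. For every constant $c$, messages of $O(n^{1/3}\log^2n)$ bits suffice for error $n^{-c}$.
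\end{theorem}

This answers Question~\ref{q:upper}. Unlike the protocol of~\cite{HKTZZ19}, ours does not produce a spanning forest. We measure communication only, and the referee we describe takes exponential time. Most of the paper, Section~\ref{sec:lower}, is devoted to showing that the exponent $1/3$ is the right one.

\begin{theorem}\label{thm:lower}
Every private-coin protocol that decides connectivity of simple $n$-vertex graphs with error at most $1/3$ has messages of $\Omega(n^{1/3}/\log^{2/3}n)$ bits.
\end{theorem}

Together, the theorems answer Question~\ref{q:lower}. In particular, the shared randomness in~\cite{AGM12} cannot be removed without an exponential increase in message length. The proof also shows that the quadratic gain in cut amplification is optimal up to logarithmic factors, among all deterministic or private-coin sketches (Section~\ref{subsec:remarks}).

\lead{Open problems.}
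Our bounds differ by a factor of $\log^{7/3}n$. What is the correct power of the logarithm? A larger question is whether deterministic protocols need $n^{1-o(1)}$ bits. By Theorem~\ref{thm:upper}, a proof of this would have to fail for private coins.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Model and notation.}
Logarithms are in base two. We write $N(v)$ for the neighborhood of $v$, and $\delta(S)$ for the set of edges with exactly one endpoint in $S$. A \emph{$k$-bit private-coin protocol} specifies a distribution on $\{0,1\}^k$ for every $v\in[n]$ and every possible neighborhood of $v$. Given the graph, the vertices draw their messages independently from these distributions. The referee knows who sent each message and may use coins of its own. Allowing messages of length at most $k$ changes the cost by at most one bit.

\subsection{Information and affinity}

Besides the chain rule and the data processing inequality, we use two standard properties of mutual information.

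\begin{fact}\label{fact:info}
\begin{enumerate}
\item[(a)] If $X$ and $Y$ are independent given $Z$, then $I(X;R\mid Z)\le I(X;R\mid Y,Z)$. Consequently, if $X_0,\dots,X_p$ are independent given $Z$, then $\sum_\ell I(X_\ell;R\mid Z)\le I(X_0,\dots,X_p;R\mid Z)$.
\item[(b)] If $R_1,\dots,R_s$ are independent given $(X,Z)$, then $I(X;R_1,\dots,R_s\mid Z)\le\sum_iI(X;R_i\mid Z)$.
\end{enumerate}
\end{fact}

The \emph{affinity}, or Bhattacharyya coefficient, of two distributions on a finite set is
\[
 \BC(P,P')=\sum_\rho\sqrt{P(\rho)P'(\rho)}.
\]
It lies in $[0,1]$ and is multiplicative over product distributions. It bounds total variation distance by $\TV(P,P')\le\sqrt{1-\BC(P,P')^2}$.

The next lemma is the classical fact that the cutoff rate of a channel is at most its mutual information~\cite{Gal68}. A proof appears in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lem:cutoff}
Let $x,x'$ be independent and identically distributed on a finite set, and let $R$ be drawn from a distribution $P_x$ determined by $x$. Then $\mathbb E\,\BC(P_x,P_{x'})\ge2^{-I(x;R)}$.
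\end{lemma}

\section{Technical overview}

\subsection{The upper bound}

After sampling, the referee knows a refinement of the component partition, and only $O(n/q)$ edges run between its parts. To finish, it need not recover any of these edges. It suffices to test, for each union $S$ of parts, whether $\delta(S)$ is empty. All these cuts have $O(n/q)$ edges, so cut amplification decides all of them at once with $t=O(\sqrt{n/q})$. The cost is $\widetilde O(q+\sqrt{n/q})$, which is minimized at $q\approx n^{1/3}$.

\subsection{The lower bound}

The protocol suggests what a hard instance for $k$-bit messages should look like. It should have two sides joined by somewhat more than $k^2$ edges, to defeat cut amplification. The endpoints of these edges should have degree somewhat more than $k^3$, to defeat sampling.

\lead{Why one hard distribution is not enough.}
On any fixed input distribution, some fixed seed makes the sketches of~\cite{AGM12} succeed with high probability. The hard instances must therefore depend on the protocol. We find them by a collision argument.

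\lead{Planting the cut after the collision.}
Take $m$ disjoint pairs $a_i,a'_i$, and let $x\in\{0,1\}^m$ record which pairs are edges. Vectors $\alpha,\beta\in\{0,1\}^m$ assign the $a_i$ and the $a'_i$ to two sides. We first find $x,x'$ that induce similar message distributions for many assignments. Only then do we choose $\alpha,\beta$, so that no edge of $x$ crosses between the sides and some edge of $x'$ does.

This order of choices is inspired by the planted cut distribution of~\cite{PT26}, where collisions are forced between graphs whose differences follow a hidden cut. A partition is also chosen to fit a collision in~\cite{RT26}. Our last step fixes a colliding pair and searches the large set of assignments on which it collides. It resembles the pigeonhole argument of Yang and Zhang~\cite{YZ25} for number-on-forehead protocols.

\lead{Repetition separates private coins from public coins.}
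To obtain the collision, we run the protocol $s=\Theta(m)$ times on the same random $x$. With public coins, each run could reveal a new hash of $x$, and the runs together would determine it. With private coins, we show that all $s$ runs reveal only
\[
 \widetilde O(k^2)+m/10+\widetilde O(smk/n)
\]
bits about $x$. The first term corresponds to the fixed sketches in our protocol, and the last to sampling. For suitable $m=\widetilde\Theta(k^2)$ and $n=\widetilde\Theta(k^3)$, the total is a small fraction of $m$. Lemma~\ref{lem:cutoff} then supplies the collision.

\lead{Virtual messages.}
Suppose that a set $K$ of vertices has random edges to $N$ background vertices, and that these edges are resampled in each run. Let $u$ be one more vertex, whose edges to $K$ stay fixed. Identifiers are random, so $K$ cannot tell $u$ from the background; hiding a vertex in this way is familiar from~\cite{NY19}. Hence, once we are given a message that $u$ \emph{would} send as a background vertex, a run adds only $|K|k/N$ bits about the edges of $u$. Coins are private, so one such virtual message serves for all runs, and we pay its $k$ bits only once. A similar argument applies to the fixed edges of a single vertex.

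\lead{From stars to a matching.}
These bounds say that an edge is well hidden inside a star of many more than $k$ unknown edges. The edges of $x$ form a matching, and we cannot afford $k$ bits for each of them. We therefore join the $a_i$ to a common set of $O(k)$ \emph{ports}, and join the ports to $\widetilde O(k)$ \emph{hubs}. The edges from $a_i$ to the ports hide the edge $a_ia'_i$. They are hidden in turn by the hub--port edges, of which there are only $\widetilde O(k^2)$.

Composing these two steps is the main difficulty. The hubs are adjacent to the ports but not to $a'_i$, which breaks the symmetry that the first step needs. We arrange the ports in levels of doubling size, each with its own hubs. Revealing the hubs of one level restores the symmetry at that level, and an induction over the levels completes the proof.

\lead{Roadmap.}
Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}. Sections~\ref{subsec:distribution} and~\ref{subsec:collision} define the hard instances and reduce Theorem~\ref{thm:lower} to an information bound. Section~\ref{subsec:information} proves that bound.

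\section{Upper bound}\label{sec:upper}

\subsection{The ingredients}

\paragraph{Sampling.}
In a \emph{random $q$-out subgraph} of $G$, each vertex $v$ independently selects a uniformly random set of $\min\{q,\deg v\}$ incident edges. An edge is kept if either endpoint selects it.

\begin{theorem}[{\cite[Theorem~1.2]{HKTZZ19}}]\label{thm:kout}
There are constants $c_0,c_1$ such that, for every simple $n$-vertex graph $G$ and every $q\ge c_0\log n$, the expected number of edges of $G$ joining different components of a random $q$-out subgraph is at most $c_1n/q$.
\end{theorem}

\paragraph{Cut amplification.}
For every integer $1\le t<n/4$, there is a bipartite graph with left side $[n]$, right side $[d]$, where $d=O(t\log n)$, and uniform left degree $\Delta\ge1$, such that
\begin{equation}\label{eq:expansion}
 |\Gamma(U)|\ge\tfrac34\Delta|U|\qquad\text{for all }U\subseteq[n]\text{ with }|U|\le2t.
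\end{equation}
Here $\Gamma(U)$ is the set of right neighbors of $U$; see~\cite[Proposition~6]{BGIKS08}. Fix one such graph as part of the protocol, and let $b_v\in\{0,1\}^d$ be the indicator vector of $\Gamma(\{v\})$. Working over the integers, put
\[
 \sigma_v=\sum_{u\in N(v)}b_u,\qquad \Phi(S)=\sum_{v\in S}b_v\sigma_v^{\mathsf T}.
\]

\begin{lemma}[Parter and Tzalik~{\cite[Section~4.1]{PT26}}]\label{lem:amplification}
If $\delta(S)=\varnothing$, then $\Phi(S)$ is symmetric. If $0<|\delta(S)|\le3t^2/4$, then $\Phi(S)$ is not symmetric.
\end{lemma}

For completeness, Appendix~\ref{sec:missing} gives their argument.

\subsection{The protocol}

The parameters are integers $q\ge c_0\log n$ and $L\ge1$. Set $t=\lceil2\sqrt{c_1n/q}\,\rceil$. We may assume that $n$ is large, so that $t<n/4$.

\paragraph{Encoding.}
Vertex $v$ sends $\sigma_v$, together with $L$ independent uniformly random sets of $\min\{q,\deg v\}$ neighbors.

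\paragraph{Decoding.}
Let $G'$ be the graph on $[n]$ formed by the reported edges. For every union $S$ of components of $G'$, the referee computes $\Phi(S)$ and \emph{accepts} $S$ if this matrix is symmetric. It places two vertices in the same part exactly when no accepted set separates them.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\textbf{Correctness:}
The graph $G'$ is a union of $L$ independent $q$-out subgraphs. By Theorem~\ref{thm:kout} and Markov's inequality, each of them leaves more than $3c_1n/q$ edges between its components with probability at most $1/3$. Adding edges to a subgraph cannot increase this number. Thus, with probability at least $1-3^{-L}$, at most $3c_1n/q\le3t^2/4$ edges of $G$ join different components of $G'$.

In that event, every tested set $S$ has $|\delta(S)|\le3t^2/4$. By Lemma~\ref{lem:amplification}, it is accepted exactly when $\delta(S)=\varnothing$. Every component of $G$ is among the tested sets, so the output is correct.

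\medskip\noindent\textbf{Message length:}
The samples take $O(Lq\log n)$ bits. The vector $\sigma_v$ has $d$ entries in $\{0,\dots,n\}$ and takes $O(t\log^2n)$ bits. For $L=1$ and $q=\lceil n^{1/3}\log^{2/3}n\rceil$, both terms are $O(n^{1/3}\log^{5/3}n)$. For $L=\lceil c\log n\rceil$ and $q=\lceil n^{1/3}\rceil$, both are $O(n^{1/3}\log^2n)$.
\end{proof}

\section{Lower bound}\label{sec:lower}

Given $k\ge1$, let $w=2^J$ be the power of two with $200k\le w<400k$, and set
\begin{equation}\label{eq:parameters}
 h=100Jk,\qquad m=50hw,\qquad s=35m,\qquad N=100Jsk,\qquad r=N/w.
\end{equation}
All of these are integers, and $N=O(k^3\log^2(2k))$. Theorem~\ref{thm:lower} is therefore a consequence of the following statement.

\begin{theorem}\label{thm:impossible}
If $n\ge13N$, no $k$-bit private-coin protocol decides connectivity of $n$-vertex graphs with error at most $1/3$.
\end{theorem}

For the rest of the section, fix $n\ge13N$ and a $k$-bit private-coin protocol.

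\subsection{The hard distribution}\label{subsec:distribution}

We define graphs on a set of $n$ \emph{roles}. A uniformly random bijection $\iota$ from the roles to $[n]$ then gives them identifiers.

\paragraph{Vertices.}
There are two \emph{anchors} $z_0,z_1$, and $2m$ \emph{terminals} $a_1,\dots,a_m,a'_1,\dots,a'_m$. We call $a_i$ and $a'_i$ \emph{partners}. There are also four disjoint \emph{clouds} $C_0,C_1,C'_0,C'_1$. Each cloud consists of the following disjoint sets:
\begin{itemize}
\item \emph{ports} $U_0,\dots,U_{J-1}$, with $|U_j|=2^j$;
\item \emph{hubs} $H_0,\dots,H_{J-1}$, with $|H_j|=h$;
\item for each hub in $H_j$, its own set of $w-2^j$ \emph{decoys};
\item the \emph{background}, made of $N$ \emph{singletons} and $r$ \emph{blocks} $(P_\ell,D_\ell)$, with $|P_\ell|=|D_\ell|=w$.
\end{itemize}
This uses at most $2+2m+4(w+Jh+Jhw+3N)\le13N-w$ roles. The others, at least $w$ of them, are \emph{spare}.

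\paragraph{Edges.}
An \emph{instance} is a triple $(\alpha,\beta,x)$ of vectors in $\{0,1\}^m$. It assigns $a_i$ to the cloud $C_{\alpha_i}$ and $a'_i$ to the cloud $C'_{\beta_i}$. The \emph{rows} of a cloud are its hubs and the terminals assigned to it. Each row $v$ has a \emph{window} $W(v)$ of exactly $w$ roles. The window of a terminal consists of its partner and all ports of its cloud. The window of a hub in $H_j$ consists of $U_j$ and that hub's decoys.

The graph has four kinds of edges, and all random choices below are independent.
\begin{enumerate}
\item \emph{Anchor edges.} For $e\in\{0,1\}$, the anchor $z_e$ is adjacent to all of $C_e\cup C'_e$ and to the terminals assigned to these two clouds. The spare roles are adjacent to $z_0$.
\item \emph{Matching edges.} The pair $a_ia'_i$ is an edge exactly when $x_i=1$.
\item \emph{Fixed edges.} Each row is adjacent to each port and each decoy in its window with probability $1/2$.
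\item \emph{Fresh edges.} Within each cloud, each row is adjacent to each singleton, and to each vertex of $P_1\cup\dots\cup P_r$, with probability $1/2$. Each pair in $P_\ell\times D_\ell$ is also an edge with probability $1/2$.
\end{enumerate}
We call the indicators in items 3 and 4 \emph{fixed bits} and \emph{fresh bits}. The anchor edges form two stars that partition the roles, and only matching edges can join these stars. This gives:

\begin{observation}\label{obs:connected}
The graph is connected if and only if some $i$ has $x_i=1$ and $\alpha_i\ne\beta_i$.
\end{observation}

\paragraph{Setups and traces.}
We draw fixed bits for each terminal in both clouds to which it might be assigned. The \emph{setup} $\lambda$ consists of $\iota$ and all fixed bits. Its distribution does not depend on the instance.

The \emph{trace} of a cloud is the list of messages of its rows and its background. Once the setup and the instance are fixed, the remaining randomness consists of the fresh bits and the private coins. The four traces are then independent. The joint law of the traces of $C_0,C_1$ depends on $(\lambda,\alpha,x)$ but not on $\beta$, and we denote it by $\Law_{\alpha,x}$, suppressing $\lambda$. Likewise, the traces of $C'_0,C'_1$ have a joint law $\Law'_{\beta,x}$.

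The neighborhoods of the anchors, ports, decoys, and spare roles are determined by $(\lambda,\alpha,\beta)$. Hence the list of all messages has law
\begin{equation}\label{eq:product}
 \Law_{\alpha,x}\otimes\Law'_{\beta,x}\otimes\Law''_{\alpha,\beta},
\end{equation}
where the last factor does not depend on $x$.

\subsection{From collisions to a planted cut}\label{subsec:collision}

In the next definition, the two families of clouds are deliberately evaluated at the same vector $\alpha$.

\begin{definition}
Fix a setup. We say that $x$ and $x'$ \emph{collide at $\alpha$} if
\[
 \BC\bigl(\Law_{\alpha,x}\otimes\Law'_{\alpha,x},\ \Law_{\alpha,x'}\otimes\Law'_{\alpha,x'}\bigr)\ge0.98.
\]
\end{definition}

\begin{claim}\label{cl:few}
Suppose that the protocol has error at most $1/3$, and let $\alpha,x,x'$ be independent and uniform. For every setup, $x$ and $x'$ collide at $\alpha$ with probability at most $(7/8)^m$.
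\end{claim}
\begin{proof}
Fix $x,x'$, and let $F=\{i:x_i=0,\ x'_i=1\}$. Suppose that $x$ and $x'$ collide at two distinct vectors $\alpha,\beta$ that agree outside $F$. By Observation~\ref{obs:connected}, the instance $(\alpha,\beta,x)$ always gives a disconnected graph, and $(\alpha,\beta,x')$ always gives a connected one. Correctness requires their message laws to have total variation distance at least $1/3$. By~\eqref{eq:product}, however, the affinity of these laws is
\[
 \BC(\Law_{\alpha,x},\Law_{\alpha,x'})\cdot\BC(\Law'_{\beta,x},\Law'_{\beta,x'})\ge0.98^2.
\]
Here the collision at $\alpha$ bounds the first factor, and the collision at $\beta$ bounds the second. The distance is thus at most $\sqrt{1-0.98^4}<1/3$, a contradiction.

It follows that each assignment of the coordinates outside $F$ extends to at most one vector at which $x,x'$ collide. The collision probability is therefore at most $\mathbb E\,2^{-|F|}=(3/4+1/8)^m$.
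\end{proof}

The next theorem will force many more collisions. It does not assume that the protocol is correct.

\begin{theorem}\label{thm:information}
Fix $\alpha$. Let $\lambda$ be a random setup, and let $x$ be uniform and independent of $\lambda$. Given $(\lambda,x)$, let $R$ consist of $s$ independent samples from $\Law_{\alpha,x}\otimes\Law'_{\alpha,x}$. Then $I(x;R\mid\lambda)\le m/6$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:impossible} from Theorem~\ref{thm:information}]
Apply Lemma~\ref{lem:cutoff} to $R$ for each $(\lambda,\alpha)$, and average using Jensen's inequality. Since affinity is multiplicative, we obtain
\[
 \mathbb E_{\lambda,\alpha,x,x'}\,
 \BC\bigl(\Law_{\alpha,x}\otimes\Law'_{\alpha,x},\ \Law_{\alpha,x'}\otimes\Law'_{\alpha,x'}\bigr)^s\ge2^{-m/6}.
\]
If the protocol has error at most $1/3$, Claim~\ref{cl:few} bounds the left side by $(7/8)^m+0.98^{35m}$. Since $0.98^{35}<1/2$, this gives $2^{-m/6}\le2(7/8)^m$. That is false, because $\log(8/7)>0.19$ and $m\ge50$.
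\end{proof}

\subsection{Proof of the information bound}\label{subsec:information}

We analyze one cloud at a time. Fix a cloud, let $A$ be the set of terminals assigned to it, and let $\Rows=A\cup H_0\cup\dots\cup H_{J-1}$ be its set of rows. A \emph{cell} is a pair $(v,u)$ with $v\in\Rows$ and $u\in W(v)$. Let $y_{v,u}$ indicate whether $vu$ is an edge. If $u$ is the partner of $v$, this is a coordinate of $x$. Otherwise it is a fixed bit. The bits $y_{v,u}$ are uniform, mutually independent, and independent of $\iota$.

Throughout this subsection, \emph{every information quantity is conditioned on $\iota$}. We repeatedly use the following symmetry. Suppose that an experiment is described in terms of roles, and that a permutation $\tau$ of the roles preserves this description. Since $\iota\circ\tau$ is also uniform, renaming the variables according to $\tau$ leaves every information quantity unchanged.

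We also use \emph{virtual messages}. These are obtained by running the protocol at a role, with new coins, on a neighborhood of our choice. They appear only in the analysis and need not be consistent with any graph.

\subsubsection{Views}

\begin{definition}
For $K\subseteq\Rows$, a \emph{$K$-view} consists of the messages of the rows in $K$, the messages of the background, and all fresh bits at the rows outside $K$. Let $R_K$ consist of $s$ such views, generated with the same $(\iota,y)$ and with independent fresh bits and coins. For disjoint sets of cells $E,Z$, define
\[
 f_K(E\hid Z)=I\bigl(y_E;R_K\bigm| y_{\overline{E\cup Z}}\bigr),\qquad f_K(E)=f_K(E\hid\varnothing),
\]
where the bar denotes the complement in the set of cells.
\end{definition}

Thus $f_K(E\hid Z)$ measures what $s$ views reveal about $E$ when $Z$ is hidden and all other cells are known. An $\Rows$-view is exactly the trace of the cloud. The cells in rows outside $K$ do not affect $R_K$, so hiding or revealing them does not change $f_K$.

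\begin{observation}\label{obs:rules}
For pairwise disjoint sets of cells $E,E',Z$:
\begin{enumerate}
\item[(a)] $f_K(E\cup E'\hid Z)=f_K(E\hid Z\cup E')+f_K(E'\hid Z)$.
\item[(b)] $f_K(E\hid Z\cup E')\le f_K(E\hid Z)$.
\item[(c)] If $K\subseteq K'$ and all cells of $E$ lie in rows of $K$, then $f_{K'}(E\hid Z)\le f_K(E\hid Z)$.
\end{enumerate}
In particular, $f_K(E\hid Z)$ is monotone and subadditive in $E$.
\end{observation}
\begin{proof}
Part (a) is the chain rule, and (b) is Fact~\ref{fact:info}(a). For (c), let $O$ be the set of cells in rows outside $K$. A $K$-view and $y_O$ determine the neighborhood of every row in $K'\setminus K$. We can therefore sample $R_{K'}$ from $(R_K,y_O)$ using new coins. Since $y_O$ is independent of $(R_K,y_{\overline O})$, data processing gives
\[
 f_{K'}(E\hid Z)\le I\bigl(y_E;R_K,y_O\bigm| y_{\overline{E\cup Z}}\bigr)=f_K(E\hid Z).\qedhere
\]
\end{proof}

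\subsubsection{One virtual message serves all runs}

The next lemma is the step that has no public-coin analogue. In it, $B_\ell$ should be thought of as a privately randomized summary of $X_\ell$.

\begin{lemma}\label{lem:virtual}
Suppose that $(X_0,B_0),\dots,(X_p,B_p)$ and $Y$ are mutually independent given $\Lambda$. Let $M\in\{0,1\}^\kappa$ be generated from $(\Lambda,X_0,\dots,X_p,Y)$ with independent coins. Assume that
\[
 \eta_\ell=I(X_\ell;M\mid\Lambda,Y,B_0,\dots,B_p)
\]
has the same value for all $0\le\ell\le p$. Let $T=(M,Y,B_1,\dots,B_p)$, and let $T^1,\dots,T^s$ be independent copies of $T$ given $(\Lambda,X_0)$. Then
\[
 I(X_0;T^1,\dots,T^s\mid\Lambda)\le I(X_0;B_0\mid\Lambda)+\frac{s\kappa}{p+1}.
\]
\end{lemma}
\begin{proof}
The variables $X_0,\dots,X_p$ remain independent given $(\Lambda,Y,B_0,\dots,B_p)$. By Fact~\ref{fact:info}(a), $\sum_\ell\eta_\ell\le\kappa$, and so $\eta_0\le\kappa/(p+1)$.

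Given $(\Lambda,X_0)$, draw a single $B_0$ independently of $T^1,\dots,T^s$. Since $B_0$ and $T$ are independent given $(\Lambda,X_0)$, each tuple $(\Lambda,X_0,B_0,T^i)$ has the law of $(\Lambda,X_0,B_0,T)$. The chain rule and Fact~\ref{fact:info}(b) give
\[
 I(X_0;T^1,\dots,T^s\mid\Lambda)\le I(X_0;B_0\mid\Lambda)+s\,I(X_0;T\mid\Lambda,B_0).
\]
Finally, $(Y,B_1,\dots,B_p)$ is independent of $(X_0,B_0)$ given $\Lambda$, so $I(X_0;T\mid\Lambda,B_0)=\eta_0$.
\end{proof}

We apply the lemma first to the edges at a port, and then to the window of a terminal. Put
\[
 \varepsilon=\frac kh+\frac{sk}N=\frac1{50J}.
\]

\begin{lemma}[Ports]\label{lem:port}
Let $a\in A$, $u\in U_j$, and $K=H_j\cup\{a\}$. Then $f_K\bigl(\{(a,u)\}\hid H_j\times\{u\}\bigr)\le\varepsilon$.
\end{lemma}
\begin{proof}
\emph{Hiding the port among the singletons.}
Let $u_1,\dots,u_N$ be the singletons of the cloud, and put $u_0=u$. We apply Lemma~\ref{lem:virtual} with $p=N$ and the following variables.
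\begin{itemize}
\item $\Lambda$ consists of $\iota$ and the bits of all cells in rows of $K$, except those in $K\times\{u\}$.
\item $X_\ell$ lists the edge indicators between $K$ and $u_\ell$. In particular, $X_0=y_{K\times\{u\}}$.
\item For $\ell\ge1$, $B_\ell$ consists of the fresh bits between $u_\ell$ and $\Rows\setminus K$, and the message of $u_\ell$.
\item $B_0$ is generated as though $u$ were a singleton. Draw new uniform bits between $u$ and $\Rows\setminus K$. Then $B_0$ consists of these bits and a virtual message of $u$. The neighborhood used is the cloud's anchor together with the rows indicated by $X_0$ and the new bits.
\item $Y$ consists of the fresh bits at the blocks, and $M$ consists of the messages of $K$. Thus $\kappa=(h+1)k$.
\end{itemize}
The independence assumptions hold because these variables use disjoint edge bits and private coins. In this experiment, $u_0,\dots,u_N$ are all treated alike. Exchanging $u_0$ with $u_\ell$ therefore shows that $\eta_0=\eta_\ell$. The new bits in $B_0$ are independent of $X_0$, so $I(X_0;B_0\mid\Lambda)\le k$.

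A $K$-view can be sampled from $T$, because $Y$ determines the neighborhoods of all block vertices. We conclude that
\begin{equation}\label{eq:column}
 f_K(K\times\{u\})\le k+\frac{s(h+1)k}N.
\end{equation}

\emph{Hiding the terminal among the hubs.}
For $v\in K$, the set $W(v)\setminus U_j$ has size $w-2^j$. These sets are pairwise disjoint. Their members send no message in a $K$-view, and they enter it only as possible neighbors of their own row $v$. Thus, for $v\in H_j$, exchanging $a$ with $v$ and $W(a)\setminus U_j$ with $W(v)\setminus U_j$ preserves the experiment that generates $R_K$. Consequently,
\[
 f_K\bigl(\{(v,u)\}\hid(K\setminus\{v\})\times\{u\}\bigr)
\]
has the same value for all $h+1$ rows $v\in K$. By Observation~\ref{obs:rules}(a) and (b), the sum of these values is at most $f_K(K\times\{u\})$. Dividing~\eqref{eq:column} by $h+1$ proves the lemma.
\end{proof}

\begin{lemma}[Windows]\label{lem:window}
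For every $a\in A$, we have $f_{\{a\}}\bigl(\{a\}\times W(a)\bigr)\le2k+sk/r\le w/50$.
\end{lemma}
\begin{proof}
\emph{Hiding the window among the blocks.}
Put $P_0=W(a)$, and let $D_0$ be a set of $w$ spare roles. We apply Lemma~\ref{lem:virtual} with $p=r$, $\Lambda=\iota$, and the following variables.
\begin{itemize}
\item $X_\ell$ lists the edge indicators between $a$ and $P_\ell$. In particular, $X_0=y_{\{a\}\times W(a)}$.
\item For $\ell\ge1$, $B_\ell$ consists of the fresh bits between $P_\ell$ and $\Rows\setminus\{a\}$, and the messages of $P_\ell\cup D_\ell$.
\item $B_0$ is generated in the same way from a virtual block $(P_0,D_0)$. All vertices of this block are adjacent to the cloud's anchor. The edges between $P_0$ and $a$ are given by $X_0$. The edges between $P_0$ and $D_0\cup(\Rows\setminus\{a\})$ are given by new uniform bits.
\item $Y$ consists of the fresh bits at the singletons, and $M$ is the message of $a$. Thus $\kappa=k$.
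\end{itemize}
The independence assumptions hold as before. Exchanging $(P_0,D_0)$ with $(P_\ell,D_\ell)$ shows that $\eta_0=\eta_\ell$. An $\{a\}$-view can be sampled from $T$, because $Y$ determines the neighborhoods of the singletons. Hence
\[
 f_{\{a\}}\bigl(\{a\}\times W(a)\bigr)\le I(X_0;B_0)+sk/r.
\]

\emph{A block reveals little about one row.}
We show that $I(X_0;B_0)\le2k$ by applying Lemma~\ref{lem:virtual} inside the virtual block, with $p=w$ and a single copy of $T$. Write $D_0=\{d_1,\dots,d_w\}$ and $d_0=a$. Let $\widetilde X_i$ list the edge indicators between $d_i$ and $P_0$, so that $\widetilde X_0=X_0$. For $0\le i\le w$, let $\widetilde B_i$ be a virtual message of $d_i$ whose neighborhood is the anchor together with the vertices of $P_0$ indicated by $\widetilde X_i$. Let $\widetilde Y$ be the bits between $P_0$ and $\Rows\setminus\{a\}$. Finally, let $\widetilde M$ be the virtual messages of $P_0$, which have $wk$ bits in total.

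The roles $d_0,\dots,d_w$ are treated alike in this experiment, and $B_0=(\widetilde M,\widetilde Y,\widetilde B_1,\dots,\widetilde B_w)$. The lemma gives
\[
 I(X_0;B_0)\le I(\widetilde X_0;\widetilde B_0)+\frac{wk}{w+1}\le2k.
\]
The last inequality in the statement follows from $2k\le w/100$ and $sk/r=w/(100J)$.
\end{proof}

\subsubsection{Hiding a single matching edge}

Let $Q=\bigcup_{j<J}H_j\times U_j$ be the set of hub--port cells, so that $|Q|<hw$. We now show that this one set hides the matching edge of every terminal.

\begin{lemma}\label{lem:doubling}
If $a\in A$ has partner $c$, then $f_\Rows\bigl(\{(a,c)\}\hid Q\bigr)\le1/25$.
\end{lemma}
\begin{proof}
For $0\le j\le J$, define
\[
 V_j=\{c\}\cup U_0\cup\dots\cup U_{j-1},\qquad
 K_j=\{a\}\cup H_j\cup\dots\cup H_{J-1}.
\]
Then $|V_j|=2^j$, $V_J=W(a)$, and $K_J=\{a\}$. Put $E_j=\{a\}\times V_j$ and $g_j=f_{K_j}(E_j\hid Q)$. We claim that
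\begin{equation}\label{eq:recursion}
 g_j\le\tfrac12g_{j+1}+2^j\varepsilon\qquad(0\le j<J).
\end{equation}
Let $F_j=\{a\}\times U_j$, so that $E_{j+1}=E_j\cup F_j$. By monotonicity and Observation~\ref{obs:rules}(a) and (c),
\begin{align}
 g_j\le f_{K_j}(E_j\cup F_j\hid Q)
 &=f_{K_j}(E_j\hid Q\cup F_j)+f_{K_j}(F_j\hid Q)\notag\\
 &\le f_{K_{j+1}}(E_j\hid Q\cup F_j)+f_{K_j}(F_j\hid Q).\label{eq:split}
\end{align}

Consider the first term of~\eqref{eq:split}. No hub in $K_{j+1}$ has a window meeting $V_j\cup U_j$. The roles in $V_j\cup U_j$ therefore enter a $K_{j+1}$-view only as possible neighbors of $a$. The sets $V_j$ and $U_j$ have the same size. Exchanging them preserves the experiment and fixes every cell of $Q$ in a row of $K_{j+1}$. This symmetry and Observation~\ref{obs:rules}(b) give
\[
 f_{K_{j+1}}(E_j\hid Q\cup F_j)=f_{K_{j+1}}(F_j\hid Q\cup E_j)\le f_{K_{j+1}}(F_j\hid Q).
\]
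By Observation~\ref{obs:rules}(a), the leftmost and rightmost quantities sum to $g_{j+1}$. So the first term of~\eqref{eq:split} is at most $g_{j+1}/2$.

For the second term, subadditivity, Observation~\ref{obs:rules}(b) and (c), and Lemma~\ref{lem:port} give
\[
 f_{K_j}(F_j\hid Q)\le\sum_{u\in U_j}f_{H_j\cup\{a\}}\bigl(\{(a,u)\}\hid H_j\times\{u\}\bigr)\le2^j\varepsilon.
\]
This proves~\eqref{eq:recursion}.

Divide~\eqref{eq:recursion} by $2^j$ and sum over $j$ to obtain $g_0\le g_J/w+J\varepsilon$. No cell of $Q$ lies in row $a$, so $g_J=f_{\{a\}}(\{a\}\times W(a))\le w/50$ by Lemma~\ref{lem:window}. Since $J\varepsilon=1/50$, we get $g_0\le1/25$. Finally, Observation~\ref{obs:rules}(c) gives $f_\Rows(\{(a,c)\}\hid Q)\le g_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:information}]
Use the assignment of terminals in the instance $(\alpha,\alpha,x)$. In one cloud, let $E$ be the set of the $|A|$ cells that pair a terminal with its partner. The $s$ traces $R_\Rows$ of this cloud depend on $(\lambda,x)$ only through $\iota$ and $y$. The bits $y_{\overline E}$ belong to $\lambda$, and the bits $y_E$ belong to $x$. Hence
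\[
 I(x;R_\Rows\mid\lambda)=f_\Rows(E)\le f_\Rows(E\cup Q)=f_\Rows(E\hid Q)+f_\Rows(Q)\le\frac{|A|}{25}+hw.
\]
The last step uses subadditivity, Lemma~\ref{lem:doubling}, and $f_\Rows(Q)\le|Q|$.

Given $(\lambda,x)$, the traces of the four clouds are independent. Each of the $2m$ terminals is assigned to exactly one cloud. Fact~\ref{fact:info}(b) and $m=50hw$ now give
\[
 I(x;R\mid\lambda)\le\frac{2m}{25}+4hw=\frac{4m}{25}<\frac m6.\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:impossible}, and hence of Theorem~\ref{thm:lower}.

\subsection{Remarks}\label{subsec:remarks}

\paragraph{The cut may be given to the referee.}
The two instances compared in Claim~\ref{cl:few} have the same setup and the same vectors $\alpha,\beta$. The lower bound therefore holds even if the referee is given a set $S$, is promised that $S$ and its complement both induce connected graphs, and must decide only whether $\delta(S)$ is empty. It also holds for deciding whether two vertices named to the referee are connected.

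\paragraph{Cut amplification is optimal.}
In these instances, the cut has at most $m=O(k^2\log(2k))$ edges. Thus, for $n\ge13N$, no $k$-bit deterministic or private-coin sketch distinguishes an empty cut from all nonempty cuts with at most $m$ edges. Lemma~\ref{lem:amplification} achieves this for cuts with up to $\Omega(k^2/\log^4n)$ edges. Hence nonlinear messages and private coins can improve the test of~\cite{PT26} by at most logarithmic factors.

\appendix

\section{Missing proofs}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
Let $P=\mathbb E_xP_x$ be the law of $R$. For $\rho$ with $P(\rho)>0$, put
\[
 i(\rho)=\mathbb E\Bigl[\log\frac{P_x(\rho)}{P(\rho)}\Bigm|R=\rho\Bigr],
\]
so that $\mathbb E\,i(R)=I(x;R)$. Bayes' rule and Jensen's inequality give
\[
 \mathbb E_x\sqrt{P_x(\rho)}
 =\sqrt{P(\rho)}\;\mathbb E\Bigl[\sqrt{P(\rho)/P_x(\rho)}\Bigm|R=\rho\Bigr]
 \ge\sqrt{P(\rho)}\;2^{-i(\rho)/2}.
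\]
Since $x$ and $x'$ are independent, a second use of Jensen's inequality yields
\[
 \mathbb E\,\BC(P_x,P_{x'})=\sum_\rho\Bigl(\mathbb E_x\sqrt{P_x(\rho)}\Bigr)^2
 \ge\mathbb E\,2^{-i(R)}\ge2^{-I(x;R)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:amplification}, following~\cite{PT26}]
An edge $uv$ inside $S$ contributes the symmetric matrix $b_ub_v^{\mathsf T}+b_vb_u^{\mathsf T}$ to $\Phi(S)$. Hence $\Phi(S)$ is symmetric exactly when
\[
 \Psi=\sum_{uv\in\delta(S),\ u\in S}b_ub_v^{\mathsf T}
\]
is symmetric. This proves the first assertion. For the second, suppose that $\Psi$ is symmetric and $\delta(S)\ne\varnothing$. We show that $|\delta(S)|>3t^2/4$.

For $i\in[d]$, let $T_i\subseteq[n]$ be the set of left neighbors of $i$ in the expander. Let $X_i$ be the set of vertices in $S$ with a $G$-neighbor in $T_i\setminus S$. Let $Y_i$ be the set of vertices outside $S$ with a $G$-neighbor in $T_i\cap S$. All terms of $\Psi$ are entrywise nonnegative, so its $i$th column has support $\Gamma(X_i)$ and its $i$th row has support $\Gamma(Y_i)$. By symmetry, $\Gamma(X_i)=\Gamma(Y_i)$.

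In particular, $X_i$ and $Y_i$ are both empty or both nonempty. In the latter case, both have more than $t$ elements. Indeed, suppose that the smaller set has size $z$, where $1\le z\le t$, and add to it $z$ elements of the other set. The two sets are disjoint, so the result has $2z$ elements. It has at most $\Delta z$ right neighbors, contradicting~\eqref{eq:expansion}.

Let $X$ be the set of endpoints in $S$ of the edges of $\delta(S)$. Some $X_i\subseteq X$ is nonempty, so $|X|>t$. Applying~\eqref{eq:expansion} to $t$ elements of $X$ gives $|\Gamma(X)|\ge3\Delta t/4$. For each $i\in\Gamma(X)$, the set $Y_i$ is nonempty, so more than $t$ cut edges have their $S$-endpoint in $T_i$. Each cut edge is counted for $\Delta$ values of $i$. Therefore $\Delta|\delta(S)|>t\,|\Gamma(X)|\ge3\Delta t^2/4$.
\end{proof}

\end{document}
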